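\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\red}{\mathrm{red}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\girth}{\operatorname{girth}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\spn}{\operatorname{sp}}
\newcommand{\Cay}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Crossed products of non-amenable actions]{A non-amenable free minimal action whose maximal and reduced crossed products agree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an action of a finitely generated group on the Cantor set that is free, minimal and non-amenable, and whose maximal and reduced crossed products agree. Thus weak containment does not imply amenability for transformation groupoids, nor for minimal groupoids. We also show that weak containment does imply amenability for second countable \'{e}tale groupoids with exact reduced $C^*$-algebra, and that some non-exact groups have no action on a compact space with weak containment.
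\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Hulanicki \cite{Hul}, a locally compact group is amenable precisely when its maximal and reduced $C^*$-algebras agree. A locally compact, Hausdorff, \'{e}tale groupoid $G$ is said to have \emph{weak containment} if the canonical map $C^*_{\max}(G)\to C^*_\red(G)$ is injective. Amenable groupoids have weak containment \cite[Corollary 5.6.17]{BO}. Willett \cite{Wil} showed that the converse fails, by combining the group bundles of Higson, Lafforgue and Skandalis \cite{HLS} with property FD of Lubotzky and Shalom \cite{LSh}. Alekseev and Finn-Sell \cite{AFS} then found principal examples.

These groupoids are far from minimal. They also do not come from actions of discrete groups, as Buss and Kranz \cite{BK} have shown that they are not inner amenable. For actions, one has the following result of Kerr \cite{Kerr} and Matsumura \cite{Mat}.

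\begin{theorem}\label{km}
An action of an exact discrete group on a compact Hausdorff space has weak containment if and only if it is amenable.
\end{theorem}

This has been extended to exact locally compact groups by Buss, Echterhoff and Willett \cite{BEW}, and to \'{e}tale groupoids that are strongly amenable at infinity by Kranz \cite{Kra}. Recently Fu, Li and Zhang \cite{FLZ} proved that weak containment implies amenability for all coarse groupoids (see also \cite{DT}). In particular, no exactness assumption is needed for the action of a countable group on its Stone--\v{C}ech compactification. Our main result is that it is needed in general.

\begin{theorem}\label{main}
There exist a finitely generated group $\Gamma$ and a free, minimal action of $\Gamma$ on the Cantor set $\Omega$ that is not amenable, but satisfies
$$
C(\Omega)\rtimes_{\max}\Gamma=C(\Omega)\rtimes_\red\Gamma.
$$
\end{theorem}

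This answers question (ii) in \cite[Section 3]{Wil}. As $\Gamma$ cannot be exact, it also answers in the negative Anantharaman-Delaroche's question \cite{AD} whether a group acting on a compact space with weak containment must be exact.

\begin{remark}
The examples of \cite{Wil,AFS} depend on an open invariant set of units for which the associated sequence of reduced $C^*$-algebras is not exact. The groupoid $\Omega\rtimes\Gamma$ is principal and minimal, so it has no such set: it is \emph{inner exact}. By \cite{AS}, the maximal crossed product in Theorem \ref{main} is simple.
\end{remark}

Two further results limit how far Theorem \ref{main} can be strengthened. The first answers question (i) in \cite[Section 3]{Wil} for second countable groupoids. Its hypothesis follows from exactness of the groupoid, and from the hypothesis used in \cite{Kra}.

\begin{theorem}\label{exact}
Let $G$ be a second countable, locally compact, Hausdorff, \'{e}tale groupoid such that $C^*_\red(G)$ is exact, or just locally reflexive. Then $G$ has weak containment if and only if it is amenable.
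\end{theorem}

Given Theorems \ref{km} and \ref{main}, one might expect every non-exact group to have a non-amenable action with weak containment. This is false.

\begin{theorem}\label{none}
There is a finitely generated (necessarily non-exact) group none of whose actions on non-empty compact Hausdorff spaces has weak containment.
\end{theorem}

Section \ref{results sec} proves Theorem \ref{main}. We start with Osajda's small cancellation labelling \cite{Osa} of a sequence of finite Cayley graphs of quotients of the free group $F$, and attach a boundary $Z$ to this sequence. Using property FD in the manner of \cite{Wil}, we find finite covers of the graphs that detect the \emph{maximal} norm on $C(Z)\rtimes F$. These covers are the relators of $\Gamma$. We then build $\Omega$ so that it contains a copy of $Z\rtimes F$, every orbit contains the covers, and the action is amenable in the Borel sense away from the translates of $Z$. Section \ref{comment sec} proves Theorems \ref{exact} and \ref{none} and records some questions.

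\section{Main result}\label{results sec}

If $\Gamma$ acts on a compact space $\Omega$, we write elements of $C(\Omega)\rtimes_\alg\Gamma$ as finite sums $\sum f_gu_g$. The reduced norm is the supremum of the norms in the representations $\lambda_\omega$ on $\ell^2(\Gamma)$, $\omega\in\Omega$, given by
$$
(\lambda_\omega(fu_g)\xi)(x)=f(x^{-1}\omega)\xi(xg).
$$

A path in a graph is \emph{reduced} if it does not backtrack; for a closed path, nothing is required at the base point. A \emph{labelling} by a set $S$ assigns to each directed edge a letter of $S^{\pm}=S\sqcup S^{-1}$, with opposite edges receiving inverse letters. It is \emph{reduced} if reduced paths have freely reduced labels. We will use the following result \cite[Theorem 2.7]{Osa}.

\begin{theorem}[Osajda]\label{osajda}
Let $(X_n)$ be finite connected graphs of uniformly bounded degree, with girth tending to infinity and bounded ratio of diameter to girth. Let $0<\kappa\leq 1/6$. After passing to a subsequence, there is a reduced labelling of $\bigsqcup X_n$ by a finite set such that no reduced path in $X_n$ of length at least $\kappa\girth(X_n)$ has the same label as any other path in $\bigsqcup X_m$.
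\end{theorem}

\subsection*{The relators}

Let $F$ be the free group on $t_1,t_2$. Fix finite index normal subgroups $H_n$ such that the Cayley graphs $X_n$ of $F/H_n$ satisfy the hypotheses of Theorem \ref{osajda}. For example, take the groups $SL(2,\mathbb{Z}/p)$ with generators $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$, for which both girth and diameter are of order $\log p$ \cite{Mar,Lub}. Apply Theorem \ref{osajda} with $\kappa=1/6$ to get a labelling by a finite set $S$, and put $\ell_n=\lceil\girth(X_n)/6\rceil$. We may assume $4\ell_n<\girth(X_n)$ for all $n$.

The group $F$ acts on the right of the vertex set $X=\bigsqcup X_n$, and on functions by $\alpha_w(f)(x)=f(xw)$. We write $v_w$ for the corresponding unitaries in crossed products.

\begin{lemma}\label{compactify}
There is a totally disconnected, compact, metrizable space $\overline X$, containing $X$ as a dense open discrete subset, with the following properties.
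\begin{enumerate}[(i)]
\item The action of $F$ extends continuously to $\overline X$, as do the two functions taking $x$ to the label of the edge from $x$ to $xt_i$.
\item $F$ acts freely on $Z:=\overline X\setminus X$.
\item The restriction map $\Phi:C(\overline X)\rtimes_{\max}F\to\prod_n C(X_n)\rtimes_{\max}F$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $v_i=v_{t_i}$ and $\alpha_i=\alpha_{t_i}$. Consider elements
\begin{equation}\label{linear}
a=a_0+\sum_{i=1}^2(a_iv_i+v_i^*a_i^*),\qquad a_0=a_0^*,
\end{equation}
with coefficients in an $F$-$C^*$-algebra $A$. A \emph{certificate} for $a$ consists of $P_i,Q_i\in A$ such that
\begin{equation}\label{cert}
\begin{pmatrix}P_i&a_i\\a_i^*&Q_i\end{pmatrix}\geq0\quad(i=1,2)
\end{equation}
and $a_0=\sum_i(P_i+\alpha_i^{-1}(Q_i))$. If one exists, then in $A\rtimes_{\max}F$ we have
$$
a=\sum_i\begin{pmatrix}1&v_i^*\end{pmatrix}\begin{pmatrix}P_i&a_i\\a_i^*&Q_i\end{pmatrix}\begin{pmatrix}1\\v_i\end{pmatrix}\geq0.
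$$

We claim that the converse holds for $A=M_k(C(X_n))$. Let $\Tr$ be the usual $F$-invariant trace on $A$, and let $\mathcal K$ be the set of sums $\sum_i(P_i+\alpha_i^{-1}(Q_i))$ with $P_i,Q_i$ satisfying \eqref{cert}. This is a non-empty closed convex subset of $A_+$, and $\mathcal K+A_+=\mathcal K$. If $a_0\notin\mathcal K$, there is therefore a positive functional $\varphi$ with $\varphi(a_0)<\inf\varphi(\mathcal K)$. Adding a small multiple of $\Tr$, we may assume $\varphi=\Tr(\rho\,\cdot\,\rho)$ with $\rho$ positive and invertible. Put $\rho_i=\alpha_i(\rho)$ and $m_i=\rho a_i\rho_i$. The elements $P_i=\rho^{-1}|m_i^*|\rho^{-1}$ and $Q_i=\rho_i^{-1}|m_i|\rho_i^{-1}$ satisfy \eqref{cert}, so $\varphi(a_0)<2\sum_i\Tr|m_i|$. Choose unitaries $U_i\in A$ with $\Tr(m_iU_i)=-\Tr|m_i|$. As $F$ is free, left multiplication by $A$ and the unitaries $v_i\xi=\alpha_i(\xi)U_i$ define a covariant representation on $L^2(A,\Tr)$. In it,
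$$
\langle a\rho,\rho\rangle=\varphi(a_0)-2\sum_i\Tr|m_i|<0,
$$
so $a$ is not positive. This proves the claim.

The entries of a certificate have norm at most $\|a_0\|$. Hence if $a$ has coefficients in $M_k(\ell^\infty(X))$ and its restrictions to all the $X_n$ are positive, then $a$ has a certificate in $M_k(\ell^\infty(X))$.

We now choose separable, unital, $F$-invariant $C^*$-subalgebras $B_0\subseteq B_1\subseteq\cdots$ of $\ell^\infty(X)$, each generated by projections. Any countable subset of $\ell^\infty(X)$ lies in such an algebra. Each $w\neq e$ fixes only finitely many points of $X$, so there is $\chi_w:X\to\{0,1,2\}$ with $\chi_w(xw)\neq\chi_w(x)$ for all but finitely many $x$. Let $B_0$ contain $c_0(X)$, all the $\chi_w$, and the characteristic functions of the level sets of the two label functions. Given $B_j$, choose for each $k$ a countable dense subset of the set of elements \eqref{linear} that have coefficients in $M_k(B_j)$ and positive restrictions to all $X_n$. Choose $B_{j+1}$ so that all of these have certificates over $B_{j+1}$. Let $B=C(\overline X)$ be the closure of $\bigcup B_j$. Then (i) and (ii) hold.

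For (iii) we use Pisier's linearization trick \cite{Pis}. The map $\Phi$ is injective on the operator system $\mathcal S=B+\sum_i(Bv_i+v_i^*B)$. If $a\in M_k(\mathcal S)$ has positive image and $\delta>0$, then $a+\delta$ is a limit of elements with certificates over $B$. Hence $a\geq0$, and $(\Phi|_{\mathcal S})^{-1}$ is unital and completely positive. Represent $B\rtimes_{\max}F$ faithfully on $\HH$, and extend $(\Phi|_{\mathcal S})^{-1}$ to a unital completely positive map $\Psi$ from the product to $\mathcal B(\HH)$. Then $\Psi\circ\Phi$ fixes $v_1$, $v_2$ and the unitaries of $B$, so these lie in its multiplicative domain. They generate $B\rtimes_{\max}F$, so $\Psi\circ\Phi$ is the identity.
\end{proof}

Let $K\subseteq H_n$ be a finite index normal subgroup of $F$, and $q:F/K\to X_n$ the quotient map. Then $C(X_n)\rtimes_{\max}F$ is represented on $\ell^2(F/K)$ by
$$
(\lambda_K(fv_w)\xi)(x)=f(q(x))\xi(xw).
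$$
This representation commutes with the free action of the deck group $H_n/K$.

\begin{lemma}\label{covers}
There are finite index normal subgroups $K_n\subseteq H_n$ of $F$ such that the Cayley graph $\Theta_n$ of $F/K_n$ has girth at least $1000\ell_n$, the group $D_n=H_n/K_n$ has order at least $n\,5^{110\ell_n}$, and
$$
\|b|_Z\|_{\max}\leq\limsup_{n\to\infty}\|\lambda_{K_n}(b|_{X_n})\|\qquad\text{for all }b\in C(\overline X)\rtimes_\alg F.
$$
\end{lemma}

\begin{proof}
Fix $n$, and let $K$ run through a decreasing cofinal sequence of finite index normal subgroups of $F$ contained in $H_n$. The first two conditions hold eventually. Under the isomorphism $C(X_n)\rtimes_{\max}F\cong M_{|X_n|}(C^*_{\max}(H_n))$, the representation $\lambda_K$ corresponds to the regular representation of $H_n/K$. The finitely generated free group $H_n$ has property FD \cite[Theorem 2.2]{LSh}, which says that the representations factoring through finite quotients compute the norm of $C^*_{\max}(H_n)$. Hence $\|\lambda_K(\cdot)\|$ increases to $\|\cdot\|_{\max}$. By Dini's theorem, we may choose $K_n$ so that $\|\cdot\|_{\max}\leq(1+\frac1n)\|\lambda_{K_n}(\cdot)\|$ on the finite dimensional space $\sum_{|w|\leq n}C(X_n)v_w$.

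Given $b$, apply Lemma \ref{compactify}(iii) to the element obtained by setting the coefficients of $b$ to zero on $X_1,\dots,X_N$. For large $N$ this gives
$$
\|b|_Z\|_{\max}\leq\sup_{n>N}\|b|_{X_n}\|_{\max}\leq\sup_{n>N}(1+\tfrac1n)\|\lambda_{K_n}(b|_{X_n})\|,
$$
and the result follows.
\end{proof}

Label $\Theta_n$ by pulling back the labelling of $X_n$. (Covers of labelled graphs are used as relators for a different purpose in \cite{AO,Osa}.) If a reduced path of length $\ell_n$ in $\Theta_n$ has the same label as a path in $\Theta_m$, then the two have the same image in $X$. So $m=n$, and the paths differ by an element of $D_n$. In particular, $D_n$ is the full group of label-preserving automorphisms of $\Theta_n$, and $(\Theta_n)$ is an instance of the following definition.

\begin{definition}\label{family}
A \emph{small cancellation family} is a sequence $(\Theta_n)$ of finite connected graphs with a reduced labelling by a finite set $S$, together with positive integers $\ell_n\to\infty$, such that:
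\begin{enumerate}[(i)]
\item $\girth(\Theta_n)\geq1000\ell_n$;
\item if a reduced path of length $\ell_n$ in $\Theta_n$ has the same label as a path in $\Theta_m$, then $m=n$ and the paths differ by a label-preserving automorphism of $\Theta_n$.
\end{enumerate}
The associated group is $\Gamma=\langle S\mid\text{labels of closed paths in the }\Theta_n\rangle$. We write $\Cay$ for its Cayley graph, $d$ for the word metric, $|x|=d(e,x)$, and $[x,x']$ for a geodesic. A \emph{relator} is the image $\Theta$ of a label-preserving map $\Theta_n\to\Cay$, and we then put $\ell_\Theta=\ell_n$.
\end{definition}

\subsection*{The geometry of the group}

This subsection applies to any small cancellation family. Write $\spn(\sigma)$ for the distance between the endpoints of a path $\sigma$ in $\Cay$. We need three standard facts.
\begin{enumerate}
\item[(S1)] Label-preserving maps $\Theta_n\to\Cay$ are isometric embeddings with convex image.
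\item[(S2)] A reduced path in two distinct relators $\Theta,\Theta'$ has length less than $\min(\ell_\Theta,\ell_{\Theta'})$.
\item[(S3)] Every reduced closed path of positive length in $\Cay$ contains a \emph{shell}: a subpath $\sigma$ lying in a relator $\Theta$, with $|\sigma|\geq997\ell_\Theta$ and $\spn(\sigma)\leq3\ell_\Theta$.
\end{enumerate}
Indeed, the family satisfies the $Gr'(\frac16)$ condition, so (S1) is \cite[Lemma 2.15]{GS}, and (S2) follows from Definition \ref{family}(ii). For (S3), pass to a simple closed subpath. By \cite[Lemma 2.4]{GS}, it bounds a disc diagram whose faces are bounded by simple closed paths in relators and whose interior arcs are pieces. An interior arc on a face from $\Theta$ thus has length less than $\ell_\Theta$. If there is only one face, we are done. Otherwise, by Greendlinger's lemma \cite[Section V.4]{LS}, there are two faces each bounded by one exterior arc and at most three interior arcs. One of these two exterior arcs does not have the base point in its interior, and is a shell.

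We now cone off the relators, as in \cite{GS}, but at a scale that depends on the relator.

\begin{definition}
A \emph{step} is either an \emph{edge step} between adjacent vertices of $\Cay$, of weight $1$, or a \emph{$\Theta$-jump} between two vertices of a relator $\Theta$, of weight $100\ell_\Theta$. A \emph{chain} is a finite sequence of consecutive steps, and the endpoints of its steps are its \emph{nodes}. Let $\hat d(z,o)$ be the least weight of a chain from $z$ to $o$, and call chains of this weight \emph{minimal}.
\end{definition}

The metric $\hat d$ is left invariant and $\hat d\leq d$. As $\ell_n\to\infty$, only finitely many chains of a given weight start at a given point. If a minimal chain contains a $\Theta$-jump, then the endpoints of the jump are at $d$-distance at least $100\ell_\Theta$, and they are the only nodes in $\Theta$. By (S1) and (S2), these endpoints determine $\Theta$.

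Given a minimal chain, replace each jump by a geodesic, which lies in the corresponding relator. The resulting path can backtrack only at a node between two jumps. If it does, move this node back along the repeated edge. This keeps the chain minimal and shortens the path. After finitely many moves we get a reduced path, which we call a \emph{route} of the chain. It comes from a minimal chain with the same edge steps as the original, and with jumps in the same relators, in the same order.

Let $\sigma$ be a subpath of a route, lying in a relator $\Theta$. By (S2), $\sigma$ does not contain the whole of a jump in another relator. Therefore
\begin{equation}\label{split}
\sigma=\sigma_1\sigma_2\sigma_3,
\end{equation}
where $\sigma_1,\sigma_3$ are parts of jumps in other relators and have length less than $\ell_\Theta$, while $\sigma_2$ is a geodesic that is either contained in one $\Theta$-jump, or is a string of at most $100\ell_\Theta$ edge steps. Any of the three may be trivial, and we take $\sigma_1$ trivial if $\sigma$ starts at a node. In particular,
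\begin{equation}\label{almost}
|\sigma|\leq\spn(\sigma)+4\ell_\Theta.
\end{equation}

For each relator $\Theta$, fix a map $p_\Theta:\Gamma\to\Theta$ taking each point to a $d$-nearest vertex of $\Theta$. When $\Theta$ is understood, we write $p=p_\Theta$ and $\ell=\ell_\Theta$.

\begin{lemma}\label{proj}
Let $\Theta$ be a relator, and let $\gamma$ be a route or a geodesic from $z$ to $o$.
\begin{enumerate}[(i)]
\item If $\gamma$ meets $\Theta$, it does so in a single subpath, which starts within $\ell$ of $pz$ and ends within $\ell$ of $po$.
\item If $\gamma$ misses $\Theta$, then $d(pz,po)\leq2\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a reduced path \emph{taut} if $|\sigma|\leq3\spn(\sigma)+4\ell_{\Theta'}$ whenever $\sigma$ is a subpath lying in a relator $\Theta'$. Routes and geodesics are taut. A shell in $\Theta'$ cannot be a subpath of a taut path extended at one end by at most $\ell_{\Theta'}$ edges, as it would then have length at most $17\ell_{\Theta'}$.

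We claim that if a taut path $\beta$ starts at $z$ and meets $\Theta$ only in its last vertex $u$, then $d(u,pz)\leq\ell$. If not, $\beta[u,pz][pz,z]$ is a reduced closed path, and so has a shell in some relator $\Theta'$. The part of this closed path in $\Theta$ is the geodesic $[u,pz]$, so $\Theta'\neq\Theta$. By (S2), the shell shares fewer than $\min(\ell,\ell_{\Theta'})$ edges with $[u,pz]$, and in particular does not contain it. So the shell is a subpath of $\beta$ or of $[pz,z]$ extended by at most $\ell_{\Theta'}$ edges. This is a contradiction.

The claim gives the statement about endpoints in (i). If a subpath $\beta$ of $\gamma$ left $\Theta$ at $u$ and first returned at $u'$, then a shell of $\beta[u',u]$ would give the same contradiction. This proves (i).

For (ii), let $m$ be a vertex of $\gamma$ nearest to $\Theta$. Let $\beta$ follow $\gamma$ from $z$ to $m$, and then follow $[m,pm]$. This path is reduced. Consider a subpath $\sigma$ of $\beta$ in a relator $\Theta'$, running from $a$ through $m$ to $b$. We have
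$$
d(m,b)+d(b,\Theta)=d(m,\Theta)\leq d(a,\Theta)\leq d(a,b)+d(b,\Theta),
$$
so $d(m,b)\leq d(a,b)$. By \eqref{almost}, $|\sigma|\leq d(a,m)+4\ell_{\Theta'}+d(m,b)\leq3d(a,b)+4\ell_{\Theta'}$. Thus $\beta$ is taut, and the claim gives $d(pm,pz)\leq\ell$. Symmetrically, $d(pm,po)\leq\ell$.
\end{proof}

Given $o\in\Gamma$, call a vertex $x$ \emph{far in $\Theta$} (from $o$) if some minimal chain from $x$ to $o$ begins with a $\Theta$-jump. Note that the ball of radius $200\ell$ about $po$ in $\Theta$ is a tree.

\begin{lemma}\label{jumps}
Fix a relator $\Theta$ and a minimal chain from $z$ to $o$, and put $r=d(pz,po)$.
\begin{enumerate}[(i)]
\item If the chain has a $\Theta$-jump, then $r\geq96\ell$.
\item If it has none and $r\geq50\ell$, then $r\leq104\ell$. Moreover, the chain then contains a string of at least $r-4\ell$ edge steps passing through the vertex $v$ of $[po,pz]$ at distance $20\ell$ from $po$. If $z\in\Theta$, the chain begins with this string.
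\item Any $x\in\Theta$ with $d(x,po)>104\ell$ is far in $\Theta$. No vertex is far from $o$ in two distinct relators.
\item The vertices of $\Theta$ that are $\hat d$-nearest to $o$ lie within $d$-distance $2\ell$ of $po$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) and (ii), a route of the chain meets $\Theta$, by Lemma \ref{proj}. Decompose the intersection as in \eqref{split}. The endpoints of $\sigma_2$ lie within $2\ell$ of $pz$ and $po$. In (i), $\sigma_2$ is the whole jump, and has length at least $100\ell$. In (ii), it is a string of at most $100\ell$ edge steps inside the tree above, and $v$ separates its endpoints in this tree. This proves (i) and (ii), and the first part of (iii) follows.

Suppose $x$ is far in both $\Theta$ and $\Theta'\neq\Theta$. A route from $x$ to $o$ beginning with a $\Theta'$-jump meets $\Theta$ in an initial segment of length less than $\ell$. So $d(x,po)\leq2\ell$, contradicting (i). Finally, a route to $o$ from a $\hat d$-nearest vertex of $\Theta$ has no other node in $\Theta$. So it too meets $\Theta$ in an initial segment of length less than $\ell$, which gives (iv).
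\end{proof}

The next lemma says that near the bulk of a large relator, minimal chains do not depend on their destination.

\begin{lemma}\label{plateau}
Let $x\in\Theta$ and let $1\leq k\leq\ell$ be an integer. Suppose every vertex of $\Theta$ within $2k+1$ of $x$ is far in $\Theta$ from $o$. If $z\notin\Theta$ and $d(z,x)\leq k$, then the first steps of the minimal chains from $z$ to $o$ are exactly the first steps of the chains of least weight from $z$ to $\Theta$.
\end{lemma}

\begin{proof}
Put $h=\hat d(\cdot,o)$. All vertices that are far in $\Theta$ have the same value of $h$, namely $100\ell+\min_\Theta h$.

Suppose some minimal chain from $z$ to $o$ has no $\Theta$-jump. As $d(pz,x)\leq2k$ and $d(x,po)\geq96\ell$, Lemma \ref{jumps}(ii) applies. It gives $v\in\Theta$ with $h(z)=\hat d(z,v)+h(v)$ and $72\ell\leq d(x,v)\leq86\ell$. A route from $x$ to $v$ lies in $\Theta$ by Lemma \ref{proj}(i), so it has no jumps in other relators. Its weight is too small for a $\Theta$-jump. Hence $\hat d(x,v)=d(x,v)$, and
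$$
d(x,v)+h(v)\leq k+h(z)\leq2k+h(x).
$$
The vertex $x'$ of $[x,v]$ at distance $2k+1$ from $x$ then has $h(x')<h(x)$. This is impossible, as both vertices are far in $\Theta$.

So every minimal chain from $z$ to $o$ has a $\Theta$-jump, and $h(z)=\hat d(z,\Theta)+100\ell+\min_\Theta h$. The parts of these chains preceding the jump are therefore exactly the chains of least weight from $z$ to $\Theta$.
\end{proof}

\subsection*{The action}

For the rest of this section, $\Gamma$ is the group associated to the family from Lemma \ref{covers}. Every label-preserving automorphism of $\Theta_n$ is a deck transformation, so each relator $\Theta$ has a canonical covering map $q_\Theta$ onto some $X_n$, and $q_{g\Theta}(gx)=q_\Theta(x)$.

For $x\in X$ and $w\in F$, let $c(x,w)\in\Gamma$ be represented by the label of the path that starts at $x$ and is spelled by $w$. By Lemma \ref{compactify}(i), $c(\cdot,w)$ extends to a locally constant function on $\overline X$, and
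$$
c(\zeta,ww')=c(\zeta,w)\,c(\zeta w,w').
$$
For $\zeta\in Z$, (S1) gives $|c(\zeta,w)|=|w|$. It follows that $w\mapsto c(\zeta,w)$ is injective. Write $T_\zeta\subseteq\Gamma$ for its image.

\begin{definition}\label{space}
Fix linear orders on $X$ and $S^\pm$. Let $L=(\Gamma\cup\{\infty\})\times(\overline X\sqcup\{*\})$, where the first factor is the one point compactification. For $o\in\Gamma$, define $y_o:\Gamma\to L$ as follows.
\begin{enumerate}[(i)]
\item $y_o(o)=(e,*)$.
\item If $x$ is far in $\Theta$ from $o$, then $y_o(x)=(x^{-1}m_\Theta(o),q_\Theta(x))$. Here $m_\Theta(o)$ minimizes $q_\Theta$ among the vertices of $\Theta$ that are $\hat d$-nearest to $o$.
\item Otherwise $y_o(x)=(s,*)$, where $s\in S^\pm$ is least such that the edge step from $x$ to $xs$ begins a minimal chain to $o$.
\end{enumerate}
Let $Y$ be the closure of $\{y_o\mid o\in\Gamma\}$ in $L^\Gamma$, with the action $(gy)(x)=y(g^{-1}x)$.
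\end{definition}

Case (ii) is unambiguous by Lemma \ref{jumps}(iii) and (iv), since $4\ell_n<\girth(X_n)$. We have $gy_o=y_{go}$, and $Y$ is compact, metrizable and totally disconnected. The value $y_o(x)$ depends only on the set of first steps of minimal chains from $x$ to $o$.

Say $y\in Y$ and $y(x)=(g,\zeta)$. Then $g=\infty$ if and only if $\zeta\in Z$, and $g=e$ if and only if $y=y_x$. If $g\notin\{e,\infty\}$, we call $xg$ the \emph{successor} of $x$. For $y=y_o$, taking successors gives a minimal chain from any point to $o$, which we call \emph{preferred}. A \emph{ray} of $y$ is an infinite sequence in which each term is followed by its successor. Given finitely many rays of $y$ and a finite initial segment of each, there is a single $o$ such that all these segments begin preferred chains to $o$.

Let $\zeta\in Z$. A \emph{$\zeta$-sequence} is a sequence of pairs $(\Theta^i,o_i)$ with the following properties: each $\Theta^i$ is a relator containing $e$; $q_{\Theta^i}(e)\to\zeta$; and for each $k$ and all large $i$, every vertex of $\Theta^i$ within $k$ of $e$ is far in $\Theta^i$ from $o_i$. Such sequences exist, as one can take $o_i\in\Theta^i$ with $|o_i|=200\ell_{\Theta^i}$.

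\begin{lemma}\label{embed}
There is a continuous injection $j:Z\to Y$ with the following properties.
\begin{enumerate}[(i)]
\item For every $\zeta$-sequence, $y_{o_i}\to j(\zeta)$.
\item The point $g^{-1}j(\zeta)$ lies in $j(Z)$ if and only if $g=c(\zeta,w)$ for some $w\in F$. In that case it equals $j(\zeta w)$.
\end{enumerate}
In particular, the points of $j(Z)$ have trivial stabilizers.
\end{lemma}

\begin{proof}
Take a $\zeta$-sequence. On any given finite subset of $\Gamma$, the sets $\Theta^i$ eventually agree with $T_\zeta$. If $z=c(\zeta,w)$, then $y_{o_i}(z)\to(\infty,\zeta w)$.

Let $z\notin T_\zeta$. Only finitely many chains of weight at most $|z|$ start at $z$. So for large $i$, the chains of least weight from $z$ to $\Theta^i$ are those from $z$ to $T_\zeta$. By Lemma \ref{plateau}, $y_{o_i}(z)$ is eventually constant. Its eventual value has first coordinate in $\Gamma$. It depends only on the intersection of $T_\zeta$ with a finite set determined by $z$, and so is locally constant in $\zeta$.

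This defines a continuous map $j$ satisfying (i). It is injective as $j(\zeta)(e)=(\infty,\zeta)$. If $g^{-1}j(\zeta)\in j(Z)$, then $j(\zeta)(g)$ has first coordinate $\infty$, so $g\in T_\zeta$. Conversely, translating a tail of a $\zeta$-sequence by $c(\zeta,w)^{-1}$ gives a $\zeta w$-sequence. This proves (ii), and the last statement follows from Lemma \ref{compactify}(ii).
\end{proof}

From now on, we identify each $\Theta_n$ with one fixed copy of it in $\Cay$.

\begin{lemma}\label{orbits}
For each $y\in Y$, there are subsets $N_n\subseteq\Theta_n$ with $|N_n|\leq|D_n|/n$ and the following property: if $x_i\in\Theta_{n_i}\setminus N_{n_i}$ and $q(x_i)\to\zeta\in Z$, then $x_i^{-1}y\to j(\zeta)$. In particular, every orbit closure in $Y$ contains $j(Z)$.
\end{lemma}

\begin{proof}
As $\Theta_n$ is finite, it has a vertex $p_n$ such that $y$ is in the closure of $\{y_o\mid p_{\Theta_n}(o)=p_n\}$. Let $N_n$ be the ball of radius $110\ell_n$ about $p_n$ in $\Theta_n$. It has at most $5^{110\ell_n}$ vertices.

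Given $(x_i)$, choose $o_i$ with $p_{\Theta_{n_i}}(o_i)=p_{n_i}$ such that the distance from $x_i^{-1}y_{o_i}$ to $x_i^{-1}y$, in a fixed metric on $Y$, tends to zero. By Lemma \ref{jumps}(iii), $(x_i^{-1}\Theta_{n_i},x_i^{-1}o_i)$ is a $\zeta$-sequence, so $x_i^{-1}y\to j(\zeta)$. The last statement holds because $q$ maps $\Theta_n\setminus N_n$ onto $X_n$ for $n\geq2$.
\end{proof}

The points $y_o$ form an infinite orbit of isolated points, so their complement in $Y$ is non-empty, closed and invariant. Fix a minimal non-empty closed invariant subset $M$ of this complement. It contains $j(Z)$. We next show that the rest of $M$ is amenable in the Borel sense. The method of bounding the number of tails of preferred rays is familiar from work on hyperfiniteness of boundary actions \cite{MS,KOO}.

\begin{lemma}\label{borel}
There are Borel maps $\mu_k:M\setminus\Gamma j(Z)\to\mathrm{Prob}(\Gamma)$ such that $\|\mu_k(gy)-g\mu_k(y)\|_1\to0$ for all $g$ and $y$.
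\end{lemma}

\begin{proof}
Let $y\in M\setminus\Gamma j(Z)$. We first show that $y$ has a ray. This is clear if every point has a successor. If not, we may translate so that $y(e)=(\infty,\zeta)$. Write $y=\lim y_{o_i}$, where $e$ is far from $o_i$ in a relator $\Theta^i$ and $q_{\Theta^i}(e)\to\zeta$. As $y\neq j(\zeta)$, this is not a $\zeta$-sequence. So after passing to a subsequence, some fixed $x$ lies in every $\Theta^i$ without being far in it. By Lemma \ref{jumps}(i), $d(x,p_{\Theta^i}(o_i))\geq96\ell_{\Theta^i}-|x|$. By Lemma \ref{jumps}(ii), for large $i$ the preferred chain from $x$ to $o_i$ begins with at least $46\ell_{\Theta^i}$ edge steps. In the limit we get a ray of $y$.

Next we show that two rays without jumps must meet. If they do not, let $\beta$ be a shortest path between them in $\Cay$, from $x$ to $x'$. For a suitable $o$, there are routes $\gamma,\gamma'$ from $x,x'$ to $o$ whose first steps are the edge steps along the two rays. Then $\gamma^{-1}\beta\gamma'$ is a reduced closed path, so it has a shell in some relator $\Theta$. By \eqref{almost}, the shell is not contained in $\gamma^{-1}$ or $\gamma'$. It therefore overlaps each of $\gamma,\gamma'$ in at most an initial segment, and by \eqref{split} these segments have length at most $101\ell$. Its part in the geodesic $\beta$ then has length at most $205\ell$. So the shell has length at most $407\ell$, a contradiction.

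Now we show that $y$ cannot have three pairwise disjoint rays. Suppose it does, and that they start at $x_1,x_2,x_3$. By the previous paragraph, we may assume that the first has infinitely many jumps. Let $k=\max_id(x_1,x_i)$, and take a $\Theta$-jump on the first ray whose starting point $u$ has $\hat d(x_1,u)>k$. Then $d(x_1,\Theta)>k$, as otherwise the end of the jump could be reached more cheaply. Lemma \ref{proj}(ii) gives $d(px_1,px_i)\leq2\ell$.

Choose $o$ such that the preferred chains from the $x_i$ to $o$ follow the rays for more than $\max\{\hat d(x_i,z)\mid z\in\Theta,\ 1\leq i\leq3\}$ steps. All their nodes in $\Theta$ then lie on the rays. A preferred $\Theta$-jump always ends at $m_\Theta(o)$, so the second and third chains have no $\Theta$-jump. By Lemma \ref{jumps}(i), $d(px_i,po)\geq94\ell$. By Lemma \ref{jumps}(ii), for $i=2,3$ the $i$th ray contains the vertex of $[po,px_i]$ at distance $20\ell$ from $po$. These two vertices coincide, as $d(px_2,px_3)\leq4\ell$ and the ball of radius $200\ell$ about $po$ in $\Theta$ is a tree. This is a contradiction.

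Rays that meet agree from then on, so the rays of $y$ fall into one or two classes under the relation of meeting. From each class, take the ray whose starting point comes first in a fixed enumeration of $\Gamma$. Let $\mu_k(y)$ be the average, over the classes, of the uniform probability measures on the first $k$ points of these rays. This is Borel in $y$. Translation by $g$ matches the classes for $y$ with those for $gy$, so $\|\mu_k(gy)-g\mu_k(y)\|_1=O(1/k)$ for fixed $g$ and $y$.
\end{proof}

A standard colouring argument now makes the action free without disturbing $j(Z)$.

\begin{lemma}\label{free}
There are a free minimal action of $\Gamma$ on a Cantor set $\Omega$ and a continuous equivariant surjection $\Omega\to M$ under which each point with trivial stabilizer has exactly one preimage.
\end{lemma}

\begin{proof}
For $g\neq e$, partition $U_g=\{y\in M\mid gy\neq y\}$ into countably many compact open sets $U$ with $gU\cap U=\varnothing$. Colouring the points of these sets greedily, one set at a time, gives a continuous $\chi_g:U_g\to\{0,1,2\}$ with $\chi_g(gy)\neq\chi_g(y)$.

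For $y\in M$ with trivial stabilizer, put $\chi^y(g,x)=\chi_g(x^{-1}y)$. Let $\Omega$ be the closure of the set of pairs $(y,\chi^y)$ in $M\times\{0,1,2\}^{(\Gamma\setminus\{e\})\times\Gamma}$, where $\Gamma$ acts on the second factor by $(h\chi)(g,x)=\chi(g,h^{-1}x)$. This set is non-empty and invariant, so it maps onto $M$. Every $(y,\chi)\in\Omega$ has $\chi(g,g^{-1})\neq\chi(g,e)$, so the action is free. By continuity of the $\chi_g$, the fibre over a point $y$ with trivial stabilizer is $\{(y,\chi^y)\}$. A non-empty closed invariant subset of $\Omega$ maps onto $M$, so it contains all these pairs and equals $\Omega$. Finally, $\Omega$ is infinite and minimal, so has no isolated points, and is thus a Cantor set.
\end{proof}

\subsection*{The crossed products}

We identify $Z$ with the preimage of $j(Z)$ in $\Omega$. As the fibres over $j(Z)$ are singletons, a sequence in $\Omega$ converges to $\zeta\in Z$ as soon as its image in $M$ converges to $j(\zeta)$. By Lemma \ref{embed}(ii), the restriction of the groupoid $\Omega\rtimes\Gamma$ to $Z$ is $Z\rtimes F$. Restriction of functions to this subgroupoid is the map
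$$
E:C(\Omega)\rtimes_\alg\Gamma\to C(Z)\rtimes_\alg F,\qquad E\Big(\sum_gf_gu_g\Big)=\sum_wa_wv_w,\quad a_w(\zeta)=f_{c(\zeta,w)}(\zeta).
$$

\begin{lemma}\label{restrict}
For all $a\in C(\Omega)\rtimes_\alg\Gamma$, we have $\|E(a)\|_{\max}\leq\|a\|_\red$.
\end{lemma}

\begin{proof}
Say $a=\sum_{|g|\leq R}f_gu_g$. Then $a_w=0$ for $|w|>R$. For $|w|\leq R$, extend $a_w$ to $b_w\in C(\overline X)$, and put $b=\sum_{|w|\leq R}b_wv_w$ and $T_n=\lambda_{K_n}(b|_{X_n})$. Fix $\omega\in\Omega$, take the sets $N_n$ that Lemma \ref{orbits} gives for its image in $M$, and let $P_n$ be the projection onto $\ell^2(\Theta_n\setminus N_n)$.

For large $n$, the vertices of $\Theta_n$ within $R$ of $x\in\Theta_n$ are the distinct points $x\,c(q(x),w)$ with $|w|\leq R$. The matrix entries of $\lambda_\omega(a)$ and $T_n$ at $(x,x\,c(q(x),w))$ are
$$
f_{c(q(x),w)}(x^{-1}\omega)\quad\text{and}\quad b_w(q(x)),
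$$
and all their other entries on $\Theta_n\times\Theta_n$ vanish. Along any sequence $x_i\in\Theta_{n_i}\setminus N_{n_i}$ with $q(x_i)\to\zeta\in Z$, both displayed quantities tend to $a_w(\zeta)$. By compactness of $\overline X$, their difference tends to zero uniformly on $\Theta_n\setminus N_n$ as $n\to\infty$. Each row and column has boundedly many non-zero entries, so
$$
\|P_n\lambda_\omega(a)P_n-P_nT_nP_n\|\to0.
$$

Choose unit vectors $\xi,\eta\in\ell^2(\Theta_n)$ with $\langle T_n\xi,\eta\rangle=\|T_n\|$. As $D_n$ acts freely, the average over $h\in D_n$ of $\|1_{N_n}h\xi\|^2+\|1_{N_n}h\eta\|^2$ is at most $2|N_n|/|D_n|\leq2/n$. As $D_n$ commutes with $T_n$, it follows that
$$
\|P_nT_nP_n\|\geq\big(1-2\sqrt{2/n}\,\big)\|T_n\|.
$$
Hence $\limsup\|T_n\|\leq\|a\|_\red$, and Lemma \ref{covers} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Any weak-$*$ limit point of the uniform probability measures on the $X_n$ is an $F$-invariant probability measure on $Z$. As $F$ is not amenable, neither is $Z\rtimes F$. Amenability passes to restrictions to closed sets of units, so the action of $\Gamma$ on $\Omega$ is not amenable.

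Let $I$ be the kernel of $C(\Omega)\rtimes_{\max}\Gamma\to C(\Omega)\rtimes_\red\Gamma$, and let $(\pi,u)$ be a covariant representation on $\HH$. We must show that $I$ acts as zero. Extend $\pi$ to bounded Borel functions; the extension is still covariant. Then $\pi(1_{\Gamma Z})$ commutes with the representation, so we may assume that this projection is $0$ or $1$.

Say it is $0$. Pull back the maps of Lemma \ref{borel} to $\Omega\setminus\Gamma Z$, and put $\xi_{k,x}(\omega)=\mu_k(\omega)(x)^{1/2}$. Define isometries $W_k:\HH\to\HH\otimes\ell^2(\Gamma)$ by $W_k\eta=\sum_x\pi(\xi_{k,x})\eta\otimes\delta_x$. If $\lambda$ is the left regular representation of $\Gamma$, then
$$
W_k^*(\pi(f)u_g\otimes\lambda_g)W_k=\pi(f\phi_{k,g})u_g,\qquad\phi_{k,g}(\omega)=\sum_x\xi_{k,gx}(\omega)\xi_{k,x}(g^{-1}\omega).
$$
The functions $\phi_{k,g}$ take values in $[0,1]$ and tend to $1$ pointwise off $\Gamma Z$, so these operators tend strongly to $\pi(f)u_g$. By Fell's absorption principle, $(\pi\otimes1,u\otimes\lambda)$ is contractive for the reduced norm. Hence so is $(\pi,u)$.

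Say instead that $\pi(1_{\Gamma Z})=1$, and let $\HH_0=\pi(1_Z)\HH$. Put
$$
Z_{w,g}=\{\zeta\in Z\mid c(\zeta,w)=g\},\qquad V_w=\sum_g\pi(1_{Z_{w,g}})u_g.
$$
The sum is finite. By Lemma \ref{embed}(ii), $g^{-1}\zeta=\zeta w$ for $\zeta\in Z_{w,g}$. So $V_w$ is a unitary on $\HH_0$, and $V_w\pi(f)V_w^*=\pi(\alpha_w(f))$ for $f\in C(Z)$, extended by zero. The cocycle identity gives $V_wV_{w'}=V_{ww'}$. Thus $(\pi,V)$ is a covariant representation of $(C(Z),F)$ on $\HH_0$.

By Lemma \ref{embed}(ii) again, $Z\cap gZ=\bigsqcup_wZ_{w,g}$. It follows that the compression of $(\pi\rtimes u)(a)$ to $\HH_0$ is $(\pi\rtimes V)(E(a))$. Lemma \ref{restrict} now gives
$$
\|\pi(1_Z)(\pi\rtimes u)(a)\pi(1_Z)\|\leq\|a\|_\red
$$
for $a$ in the algebraic crossed product, and so for all $a$ by continuity. Applying this to $a^*a$ with $a\in I$ shows that $I$ annihilates $\HH_0$. Being an ideal, $I$ also annihilates each $u_g\HH_0=\pi(1_{gZ})\HH$. These subspaces span a dense subspace of $\HH$, so we are done.
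\end{proof}

\section{Concluding remarks}\label{comment sec}

We finish with the two results on the role of exactness. The first implies that the crossed product in Theorem \ref{main} is not even locally reflexive. The way that local reflexivity is used goes back to Effros and Haagerup \cite{EH}.

\begin{proof}[Proof of Theorem \ref{exact}]
Exact $C^*$-algebras are locally reflexive \cite[Chapter 9]{BO}, so assume that $A=C^*_\red(G)=C^*_{\max}(G)$ is locally reflexive. By \cite[Corollary 3.3.8]{ADR}, it suffices to show that $(G,\mu)$ is an amenable measured groupoid for every quasi-invariant probability measure $\mu$ on $G^{(0)}$. As the isotropy groups are discrete, this is equivalent to injectivity of the von Neumann algebra $\mathcal M$ of $(G,\mu)$ \cite[Section 6.2]{ADR}.

Let $\nu$ be the integral against $\mu$ of the counting measures on the source fibres $G_x$. Let $\nu^{-1}$ be its image under inversion, and $\Delta=d\nu^{-1}/d\nu$. Then $\mathcal M$ is generated by the left convolution representation $\Lambda$ of $A$ on $L^2(G,\nu)$. The vector $\xi_0=1_{G^{(0)}}$ is cyclic, and $\mathcal M'=J\mathcal MJ$, where $(J\xi)(g)=\Delta(g)^{1/2}\overline{\xi(g^{-1})}$. Let $\overline A$ be the conjugate $C^*$-algebra, and represent the algebraic tensor product $A\odot\overline A$ by $\Pi(a\otimes\overline b)=\Lambda(a)J\Lambda(b)J$. For $f,f'\in C_c(G)$,
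$$
\langle\Pi(f\otimes\overline{f'})\xi_0,\xi_0\rangle=\psi(f\cdot\overline{f'}),\qquad\text{where }\psi(f)=\int_Gf\,\Delta^{1/2}\,d\nu
$$
and the dot denotes the pointwise product. The functional $\psi$ is a vector state of the trivial representation of $G$ on $L^2(G^{(0)},\mu)$. By weak containment, it is contractive for the reduced norm.

Let $\lambda_x$ be the regular representation on $\ell^2(G_x)$. Compressing $\lambda_x(f)\otimes\overline{\lambda_x(f')}$ by the isometry $\delta_g\mapsto\delta_g\otimes\overline{\delta_g}$ gives $\lambda_x(f\cdot\overline{f'})$. Hence
$$
\Big|\psi\Big(\sum_if_i\cdot\overline{f_i'}\Big)\Big|\leq\Big\|\sum_if_i\cdot\overline{f_i'}\Big\|_\red\leq\Big\|\sum_if_i\otimes\overline{f_i'}\Big\|_{\min}.
$$
As $\xi_0$ is cyclic, $\Pi$ is continuous for the minimal tensor norm.

Local reflexivity of $A$ is equivalent to min-continuity of the canonical map $A^{**}\odot B\to(A\otimes_{\min}B)^{**}$ for every $C^*$-algebra $B$ \cite[Section 9.2]{BO}. Take $B=\overline A$. As $\mathcal M$ is a direct summand of $A^{**}$, the product representation of $\mathcal M\odot\overline A$ is min-continuous. Now apply the same property to $\overline A$, with $B=\mathcal M$. This shows that the product representation of $\mathcal M\odot\mathcal M'$ is min-continuous. So $\mathcal M$ is semidiscrete \cite[Section 3.8]{BO}, and hence injective.
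\end{proof}

For Theorem \ref{none} we use Osajda's labelled graphs without passing to covers. The idea of separating the two norms by a signed adjacency operator on graphs of large girth also appears in \cite{FLZ}. The additional difficulty here is to find such an operator in the crossed product of an arbitrary action.

\begin{proof}[Proof of Theorem \ref{none}]
By \cite{LPS}, there are bipartite $102$-regular graphs $\Theta_n$ satisfying the hypotheses of Theorem \ref{osajda}, with girth at least $2000$. Taking $\kappa=1/2000$ and $\ell_n=\lceil\kappa\girth(\Theta_n)\rceil$ gives a small cancellation family. By \cite{MSS}, the edges of $\Theta_n$ can be given signs so that the signed adjacency matrix has norm at most $2\sqrt{101}$. Replacing $S$ by $S\times\{\pm1\}$, we may assume that the sign of an edge is a function $\epsilon(s)=\epsilon(s^{-1})$ of its label. Let $\Gamma$ be the associated group.

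Call an edge of $\Cay$ \emph{far} if both its endpoints are far from $e$ in the same relator. By Lemma \ref{jumps}(iii), the far edges form a vertex-disjoint union of subgraphs of relators. Orient all other edges so that word length does not increase along them. We claim that at most one oriented edge leaves any vertex $x$. If two led to $x'$ and $x''$, consider the reduced closed path $[e,x'][x',x][x,x''][x'',e]$. A subpath $\sigma$ of either half has $|\sigma|\leq\spn(\sigma)+1$, so a shell, in $\Theta$ say, contains both edges. One endpoint $u$ of the shell has $|u|\leq|x|-497\ell$. Hence $d(x,pe)\geq|x|-|u|\geq497\ell$, and both edges are far. This proves the claim.

Let $f$ be a $[0,1]$-valued function on the edges of $\Cay$ whose sum at each vertex is at most $103$. We estimate the norm of the adjacency operator with weights $\epsilon f$. On a relator, writing $\epsilon f=\frac12\epsilon+(f-\frac12)\epsilon$ gives the bound $\sqrt{101}+51$. The far edges therefore contribute at most this much. By the claim and Schur's test, the other edges contribute at most $2\sqrt{103}$. So the norm is at most
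\begin{equation}\label{upper}
\sqrt{101}+51+2\sqrt{103}<82.
\end{equation}

Suppose now that $\Gamma$ acts with weak containment on a non-empty compact Hausdorff space $\Omega$. Let $\Gamma$ act on $\ell^\infty(\Gamma)$ by $(g\cdot\phi)(x)=\phi(xg)$. There is then an equivariant unital positive map $\ell^\infty(\Gamma)\to C(\Omega)^{**}$, by the following argument from \cite{Mat,BEW}. In its standard form, $C(\Omega)^{**}$ is maximal abelian and the action is unitarily implemented. Extend the resulting representation of $C(\Omega)\rtimes_\red\Gamma$ to a completely positive map on $(C(\Omega)\otimes\ell^\infty(\Gamma))\rtimes_\red\Gamma$. By a multiplicative domain argument, its restriction to $\ell^\infty(\Gamma)$ is equivariant and takes values in $C(\Omega)'=C(\Omega)^{**}$.

For $s\in S^\pm$, let $\phi_s$ be the characteristic function of the set of $x$ for which the edge from $x$ to $xs$ is far. Let $\theta_s$ be that of the set of $x$ for which this edge is oriented away from $x$. Then
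$$
\phi_s=s\cdot\phi_{s^{-1}},\qquad\phi_s+\theta_s+s\cdot\theta_{s^{-1}}=1,\qquad\sum_s\phi_s\leq102,\qquad\sum_s\theta_s\leq1.
$$
Turn the inequalities into equations by adding positive slack variables. Map everything to $C(\Omega)^{**}$, and approximate weak-$*$ by positive elements of $C(\Omega)$ with the same bounds. The errors in the equations tend weakly to zero in $C(\Omega)$, so convex combinations make them small in norm. Averaging the two sides of the first equation makes it exact. We get continuous $f_s,k_s:\Omega\to[0,1]$ with
$$
f_s=s\cdot f_{s^{-1}},\qquad f_s+k_s+s\cdot k_{s^{-1}}\geq\tfrac{101}{102},\qquad\sum_sf_s\leq103,\qquad\sum_sk_s\leq2.
$$
Put $a=\sum_{s\in S^\pm}\epsilon(s)f_su_s$. By \eqref{upper}, $\|a\|_\red<82$.

Fix $\omega\in\Omega$ and a copy of each $\Theta_n$ in $\Cay$. For $x,x'\in\Theta_n$, let $\epsilon(x,x')$ be the product of the signs along a chosen geodesic. Define
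$$
\tau_n(b)=\frac1{|\Theta_n|}\sum_{x,x'\in\Theta_n}\epsilon(x,x')\,\lambda_\omega(b)_{x,x'},\qquad b\in C(\Omega)\rtimes_\alg\Gamma.
$$
For fixed $b$ these numbers are bounded. Also $\tau_n(b^*b)\geq0$ for large $n$. Indeed, for each $z\in\Gamma$, the vertices $x\in\Theta_n$ with $\lambda_\omega(b)_{z,x}\neq0$ lie in a ball of bounded radius about some $x_z\in\Theta_n$. For large $n$ this ball is a tree, so $\epsilon(x,x')=\epsilon(x_z,x)\epsilon(x_z,x')$ on it, and $\tau_n(b^*b)$ is a sum over $z$ of squares of absolute values.

An ultralimit $\tau$ of the $\tau_n$ is thus a unital positive functional on the algebraic crossed product. This algebra is spanned by unitaries, so $\tau$ is contractive for the maximal norm. Summing the lower bound for $f_s$ over the $102|\Theta_n|$ directed edges of $\Theta_n$ gives $\tau_n(a)\geq101-2-2$. Hence $\|a\|_{\max}\geq97>\|a\|_\red$, a contradiction.

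Finally, $\Gamma$ is not exact, as exact groups have amenable actions on compact spaces \cite[Chapter 5]{BO}.
\end{proof}

\begin{remark}
By Theorems \ref{main} and \ref{none}, the countable groups that act with weak containment on some non-empty compact space form a class strictly between the exact groups and all countable groups. We do not know an intrinsic description of this class. Our construction uses infinitely many relators, and the finite groups $D_n$ play an essential role in it. We do not know whether the group in Theorem \ref{main} can be taken finitely presented, or torsion free.
\end{remark}

\end{document}
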